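\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\CC}{\mathbb C}\nc{\ZZ}{\mathbb Z}\nc{\PP}{\mathbb P}
\nc{\calA}{\mathcal A}\nc{\calC}{\mathcal C}\nc{\calD}{\mathcal D}
\nc{\calE}{\mathcal E}\nc{\calH}{\mathcal H}\nc{\calK}{\mathcal K}
\nc{\calM}{\mathcal M}\nc{\calO}{\mathcal O}\nc{\calR}{\mathcal R}
\nc{\calS}{\mathcal S}\nc{\calT}{\mathcal T}\nc{\calW}{\mathcal W}
\nc{\calY}{\mathcal Y}\nc{\calZ}{\mathcal Z}
\nc{\bH}{\mathbf H}\nc{\one}{\mathbf 1}\nc{\sA}{\mathsf A}
\nc{\gl}{\mathfrak{gl}}\nc{\lam}{\lambda}
\nc{\GL}{\on{GL}}\nc{\Gr}{\on{Gr}}\nc{\Rep}{\on{Rep}}\nc{\Sph}{\on{Sph}}
\nc{\Sat}{\on{Sat}}\nc{\IC}{\on{IC}}\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}
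\nc{\Sym}{\on{Sym}}\nc{\Vect}{\on{Vect}}\nc{\IndCoh}{\on{IndCoh}}
\nc{\QCoh}{\on{QCoh}}\nc{\Maps}{\on{Maps}}\nc{\Ind}{\on{Ind}}
\nc{\pt}{\mathrm{pt}}\nc{\std}{\mathrm{std}}\nc{\coh}{\mathrm{coh}}
\nc{\ren}{\mathrm{ren}}\nc{\triv}{\mathrm{triv}}
\nc{\Dmod}{D\on{-mod}}

\begin{document}

\title{A gauge-theoretic description of the category $\Dmod(\Gr_{\GL(n)})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\calY_n$ be the stack of chains of linear maps $E_1\to\dots\to E_n=\CC^n$ with $\dim E_k=k$. The $S$-duality of Gaiotto and Witten predicts that $D$-modules on the loop space of $\calY_n$ are the same as Hecke eigen-$D$-modules on the affine Grassmannian of $\GL(n)$. We prove this for every $n$, with no assumption of equivariance or holonomicity. A renormalization is necessary: the unrenormalized category is the part of the Hecke category supported on the Gelfand--Tsetlin nilfibre. As a consequence, the category of all $D$-modules on the affine Grassmannian is recovered from the quiver, and its quasi-coherent description conjectured by Braverman and Finkelberg becomes equivalent to 3-dimensional mirror symmetry for this quiver.
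\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{General notation}
The ground field is $\CC$. Put $\calO=\CC[\![z]\!]$, $\calK=\CC(\!(z)\!)$ and $\calD^*=\on{Spec}\calK$. We write $G_n=\GL(n)$, and for $m\le n$ we embed $G_m$ in $G_n$ as the upper left corner. The affine Grassmannian $\Gr_n=G_n(\calK)/G_n(\calO)$ is the space of lattices in $\calK^n$, with base point $L_0=\calO^n$. For $g\in G_n(\calK)$ let $\deg g$ be the valuation of $\det g$. For $\lam\in\ZZ^n$ put
$$\deg\lam=\sum_i\lam_i,\qquad d(\lam)=\sum_{i<j}|\lam_i-\lam_j|,$$
so that $d(\lam)$ is the dimension of the orbit $\Gr^\lam=G_n(\calO)z^\lam L_0$.

Unless stated otherwise, categories are cocomplete dg categories, functors are continuous, and actions of loop groups are strong. The symbol $\Hom$ denotes a complex, $\Ext^*$ its cohomology, and $\calC^c$ the subcategory of compact objects of $\calC$. A thick subcategory is one closed under shifts, cones and direct summands.

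Let $\Sph_n=\Dmod(\Gr_n)^{G_n(\calO)}$, with unit object $\one$. We normalize the monoidal Satake functor $\Sat\colon\Rep(G_n)\to\Sph_n$ by
$$\Sat(V^\lam)=\IC^\lam[(n-1)\deg\lam].$$
It gives a right action of $\Rep(G_n)$ on $\Dmod(\Gr_n)$. A shift on each connected component of $\Gr_n$ identifies this action with the usual one.

\subsection{Two predictions}
Let $\calY_n$ be the stack of chains $E_1\to\dots\to E_n=\CC^n$ of arbitrary linear maps, where $\dim E_k=k$. It contains the flag variety as an open substack. The 3-dimensional gauge theory attached to $\calY_n$ is the theory $T[\GL(n)]$ of Gaiotto and Witten \cite{GW}. It has two categories of line operators,
$$\Dmod(\Maps(\calD^*,\calY_n))\qquad\text{and}\qquad \IndCoh(\Maps(\calD^*_{dR},\calY_n)),$$
and $S$-duality predicts that each of them is equivalent to the category
$$\Dmod(\Gr_n)\otimes_{\Rep(G_n)}\Vect$$
of Hecke eigen-$D$-modules; see \cite{BF1} and the introduction to \cite{HR}.

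The second prediction, in its $G_n$-equivariant form, is the conjecture of Braverman and Finkelberg \cite{BF2}. It says that $\Dmod(\Gr_n)$ and $\IndCoh(\calW_n^\triv)$ are equivalent as $\Rep(G_n)$-modules, where
$$\calW_n^\triv=\Maps(\calD^*_{dR},\calY_n)/G_n.$$
A fiberwise version for $n=2$ is proved in \cite{BF2}.

In this paper we prove the first prediction for all $n$. We do not prove the second. Our theorem reduces it to a comparison of the two categories of line operators with each other.

\subsection{$D$-modules on the loop space}\label{defs}
Let $M$ be a finite-dimensional vector space. The category $\Dmod(M(\calK))$ is the colimit of the categories $\Dmod(A/B)$, where $B\subset A\subset M(\calK)$ are lattices. The transition functors are $!$-pullbacks along projections and direct images under closed embeddings \cite{Be,Ra1}. They are fully faithful and preserve compactness. A lattice $A$ has a dualizing sheaf $\omega_A$, which is a compact object. Put
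$$\Theta_k=\Dmod(\Hom(\calK^{k-1},\calK^k)),\qquad \delta=\omega_{\Hom(\calO^{k-1},\calO^k)}.$$
The group $G_k(\calK)$ acts on $\Theta_k$ on the left. We let $h\in G_{k-1}(\calK)$ act on the right by $\varphi\mapsto\varphi h$, followed by the shift $[2\deg h]$. This is the usual half-density correction: it makes the action of the gauge group of $\calY_n$ $t$-exact.

For $0\le m\le n$ define $G_n(\calK)$-categories $\calC_{m,n}$ by
$$\calC_{m,m}=\Dmod(\Gr_m),\qquad \calC_{m,n}=\Theta_n\otimes_{G_{n-1}(\calK)}\calC_{m,n-1}.$$
They inherit a commuting action of $\Rep(G_m)$. Thus $\calC_{m,n}$ is the category of $D$-modules on the stack of chains $E_m\to\dots\to E_n=\calK^n$ of $\calK$-vector spaces, together with a lattice in $E_m$. For $m=0$ this stack is $\calY_n(\calK)=\Maps(\calD^*,\calY_n)$, and we set $\Dmod(\calY_n(\calK))=\calC_{0,n}$.

For $k\le n$ put
$$\calE_k=\Theta_n\otimes\dots\otimes\Theta_{k+1},\qquad \bH_k=G_k\times\dots\times G_{n-1}.$$
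If $m<n$, then $\calC_{m,n}$ is the category of coinvariants of $\bH_{m+1}(\calK)$ in $\calE_m^{G_m(\calO)}$. Hence there is a projection
$$q\colon\calE_m^{\bH_m(\calO)}\to\calC_{m,n}.$$
Call an equivariant object \emph{coherent} if its underlying object is compact. Let $\calC_{m,n}^\coh$ be the thick subcategory generated by the images of coherent objects under $q$. The \emph{vacuum} is
$$v=q(\delta\boxtimes\dots\boxtimes\delta)\in\calC_{m,n}^{G_n(\calO)}.$$
For $m=n$ we put $\calC_{m,n}^\coh=\Dmod(\Gr_n)^c$ and $v=\one$.

\subsection{Hecke categories}\label{hecke}
Put
$$\calH_{m,n}=\Dmod(\Gr_n)\otimes_{\Rep(G_n)}\Rep(G_m),$$
and let $x\in\calH_{m,n}^{G_n(\calO)}$ be the image of $\one$. The category $\calH_{0,n}$ is the category of Hecke eigen-$D$-modules.

Let $\sA_n=\Sym(\gl_n[-2])$. We identify its cohomology with $\CC[\gl_n]$ by the trace form. The derived Satake equivalence \cite{BeFi}, \cite[\S12]{AG} extends $\Sat$ to a monoidal functor from $G_n$-equivariant $\sA_n$-modules to $\Sph_n$, fully faithful on perfect modules. Therefore the category of $\sA_n$-modules acts on $\calH_{0,n}$. For a closed cone $\calZ\subset\gl_n$, let $(\calH_{0,n})_\calZ$ be the subcategory generated under colimits by the objects $X\otimes K$, where $K$ is a perfect $\sA_n$-module supported on $\calZ$. The cone we need is the Gelfand--Tsetlin nilfibre (cf.\ \cite{KW})
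$$\calZ_n=\{\xi\in\gl_n\mid\text{all $n$ upper left corners of $\xi$ are nilpotent}\}.$$

\begin{thm}\label{main}
Let $0\le m\le n$.
\begin{enumerate}
\item There is a functor $\Psi\colon\calH_{m,n}\to\calC_{m,n}$ which commutes with the actions of $G_n(\calK)$ and $\Rep(G_m)$ and takes $x$ to $v$.
\item The functor $\Psi$ induces an equivalence $\calH_{m,n}^c\simeq\calC_{m,n}^\coh$. In particular, the ind-completion $\Dmod^\ren(\calY_n(\calK))$ of $\calC_{0,n}^\coh$ satisfies
$$\Dmod^\ren(\calY_n(\calK))\simeq\Dmod(\Gr_n)\otimes_{\Rep(G_n)}\Vect.$$
\item For $m=0$ the functor $\Psi$ restricts to an equivalence
$$(\calH_{0,n})_{\calZ_n}\simeq\Dmod(\calY_n(\calK)).$$
\end{enumerate}
\end{thm}

For $n\ge2$ the cone $\calZ_n$ is strictly smaller than the nilpotent cone, which is the support of $x$. So the renormalization in (2) cannot be omitted.

\begin{cor}
\begin{enumerate}
\item The Langlands dual group $G_n$ acts weakly on the category $\Dmod^\ren(\calY_n(\calK))$, commuting with $G_n(\calK)$. The category of equivariant objects is $\Dmod(\Gr_n)$.
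\item The conjecture of \cite{BF2} for $\GL(n)$ holds if and only if there is a $G_n$-equivariant equivalence
$$\Dmod^\ren(\calY_n(\calK))\simeq\IndCoh(\calW_n^\triv)\otimes_{\Rep(G_n)}\Vect.$$
\item Let $\chi$ be a regular oper. The fiber at $\chi$ of the category of critical level $\widehat{\gl}_n$-modules with regular central character is equivalent to $\Dmod^\ren(\calY_n(\calK))$.
\end{enumerate}
\end{cor}

\begin{proof}
De-equivariantization identifies $\Rep(G_n)$-module categories with categories carrying a weak action of $G_n$ \cite{Ga1}. This gives (1) and (2). Raskin and Yang \cite{RY} identify the category of critical level modules with regular central character with
$$\Dmod_{\mathrm{crit}}(\Gr_n)\otimes_{\Rep(G_n)}\QCoh(\mathrm{Op}^{\mathrm{reg}}).$$
The critical twisting is integral, so the fiber of this category at $\chi$ is $\calH_{0,n}$. This gives (3).
\end{proof}

Assertion (1) supplies the hidden $\GL(n)$-symmetry expected in \cite{GW}. Assertion (3) is a form of localization on the semi-infinite flag manifold, in the spirit of \cite{FF}.

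\medskip\noindent{\bf Remarks.}
The closest earlier results concern $G_n(\calO)$-equivariant or Iwahori-monodromic objects. Braverman, Finkelberg and Nakajima \cite{BFN} proved that the ring object of $\Sph_n$ attached to our quiver is the regular sheaf. This describes the morphisms between Hecke translates of the vacuum. Lysenko \cite{Ly} compared the two Hecke actions on $\delta$, and Fu \cite{Fu} described the spherical part of $\Theta_n$; both treat other pairs of ranks as well. The Iwahori-monodromic part of the Hecke category was identified with perverse sheaves on a global model of the semi-infinite flag manifold in \cite{ABBGM}. Theorem~\ref{main} covers all congruence levels and includes non-holonomic objects. Its proof does not use these results.

Several ideas are borrowed. Proposition~\ref{gen} is a geometric form of Howe's lemma on unramified dual pairs \cite[Ch.~5]{MVW}. Our degree estimates are those of the monopole formula, as in \cite{BFN}. Proving full faithfulness through the Whittaker model follows Raskin \cite{Ra2}. The relation between (2) and (3) is parallel to those found in \cite{AG} and \cite{BF2}.

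\section{Proof of Theorem \ref{main}(1)}

\subsection{Actions of loop groups}
Let $G$ be a product of general linear groups, and let $G(\calK)$ act on a category $\calC$. We use the following standard facts and their analogues for right actions; see \cite{Be} for the general theory.

\smallskip
(A) Equivariant functors $\Dmod(\Gr_G)\to\calC$ correspond to objects $y\in\calC^{G(\calO)}$, the functor being $F\mapsto F\star y$. For a right module $\calC'$ we have
$$\calC'\otimes_{G(\calK)}\Dmod(\Gr_G)=\calC'^{\,G(\calO)}.$$
Hence $y'\in\calC'^{\,G(\calO)}$ and $y\in\calC^{G(\calO)}$ define an object $y'\odot y$ of $\calC'\otimes_{G(\calK)}\calC$. For example, $v=\delta\odot v'$, where $v'$ is the vacuum of $\calC_{m,n-1}$.

(B) A continuous right adjoint of an equivariant functor is equivariant \cite[Appendix~D]{Ga2}. Such an adjunction is therefore preserved by invariants and by relative tensor products.

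(C) Let $F\in\Dmod(\Gr_G)^c$, and let $F^\vee$ be the pullback of its Verdier dual under inversion. Then $F\star-\colon\calC^{G(\calO)}\to\calC$ has the right adjoint $F^\vee\star-$, naturally in $\calC$ \cite[Proposition~22.10.1]{FG}. If $F'$ is also compact, then $F^\vee\star F'\in\Sph_G$ is a direct image under a morphism of finite type. So it is bounded and has finite-dimensional support; we call such objects of $\Sph_G$ \emph{small}. It is coherent if $F$ and $F'$ are holonomic.

(D) Suppose that $J=G(\calO)$ acts on a category $\calC$, and that $y,y'\in\calC^J$ with $y$ coherent. By (B), the complex $\Hom_\calC(y,y')$ underlies an object of $\Dmod(\pt/J)$, whose equivariant cohomology is $\Hom_{\calC^J}(y,y')$. Equivariant cohomology is left $t$-exact, and it commutes with direct sums which are uniformly bounded below.

\begin{lem}\label{estimate}
Let $y\in\calC^{G(\calO)}$ be coherent, and suppose that $\Hom_\calC(y,z^\mu y)=\CC[-a(\mu)]$ for every coweight $\mu$. Let $T\in\Sph_G$, and suppose that its $!$-stalk $T_\mu$ at $z^\mu$ lies in degrees $\ge b(\mu)$. Then $\Hom_\calC(y,T\star y)$ lies in degrees
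$$\ge\inf_\mu\big(a(\mu)+b(\mu)-2\dim\Gr^\mu\big).$$
If all $T_\mu[-a(\mu)]$ have only even cohomology, then so does $\Hom_\calC(y,T\star y)$.
\end{lem}

\begin{proof}
The functor $F\mapsto\Hom_\calC(y,F\star y)$ on $\Dmod(\Gr_G)$ is continuous and $G(\calO)$-equivariant. Hence it equals $\Gamma_{dR}(\Gr_G,F\otimes^!\calR)$ for an equivariant $\calR$ with $!$-stalks $\calR_\mu=\CC[-a(\mu)]$. Filter $\Gr_G$ by finite closed unions of orbits. The complex $\Hom_\calC(y,T\star y)$ becomes a filtered colimit of finite extensions of the complexes $\Gamma_{dR}(\Gr^\mu,(T\otimes^!\calR)|^!_{\Gr^\mu})$. The restriction to $\Gr^\mu$ is built from copies of $\omega[-i]$, where $i$ runs over the degrees in which $T_\mu[-a(\mu)]$ has cohomology. Finally, $\Gamma_{dR}(\Gr^\mu,\omega)$ lies in even degrees $\ge-2\dim\Gr^\mu$.
\end{proof}

For lattices $A,B\subset M(\calK)$ we have $\Hom(\omega_A,\omega_B)=\CC[-2\dim(A/A\cap B)]$. For $\lam\in\ZZ^k$ and $\mu\in\ZZ^{k-1}$ put $e(\lam,\mu)=\sum_{i,j}|\lam_i-\mu_j|$. Taking the shift in \S\ref{defs} into account, we find that $\Hom_{\Theta_k}(\delta,z^\lam\delta z^{-\mu})$ is one-dimensional and lies in the even degree
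\begin{equation}\label{degree}
e(\lam,\mu)+(k-1)\deg\lam-(k-2)\deg\mu.
\end{equation}

\subsection{Convolution with $\delta$}\label{conv}
From now on $n\ge1$, $G=G_n$ and $H=G_{n-1}$. Put $\calS=\Theta_n^{G(\calO)\times H(\calO)}$. This is an $(\Sph_n,\Sph_{n-1})$-bimodule.

Fix $N>0$. Let $Y\subset\Gr_n$ be the variety of lattices $L$ with $z^NL_0\subset L\subset z^{-N}L_0$, and put
$$Q=\Hom_\calO(\calO^{n-1},z^{-N}L_0/z^NL_0),$$
$$\widetilde Y=\{(L,\varphi)\in Y\times Q\mid\on{im}\varphi\subset L/z^NL_0\}.$$
The projection $a\colon\widetilde Y\to Y$ is a vector bundle, and the projection $b\colon\widetilde Y\to Q$ is proper. For $F$ supported on $Y$, the definition of the action gives
\begin{equation}\label{ba}
F\star\delta=b_*a^!F\in\Theta_n^{H(\calO)}.
\end{equation}
In particular, $F\star\delta$ is coherent if $F$ is compact.

\begin{lem}\label{discrete}
For finite-dimensional representations $W,W'$ of $H$, the groups $\Ext^i_\calS(\delta\star\Sat W,\delta\star\Sat W')$ vanish for $i<0$ and equal $\Hom_H(W,W')$ for $i=0$.
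\end{lem}

\begin{proof}
By duality we may take $W$ trivial and $W'$ irreducible, of highest weight $\mu_0$. If $\mu_0=0$, we get the cohomology of $BG\times BH$. Let $\mu_0\ne0$, and apply Lemma~\ref{estimate} to the right action of $H(\calK)$. By \eqref{degree},
$$a(\mu)=n\sum_j|\mu_j|+(n-2)\deg\mu.$$
We can take $b(\mu)=d(\mu)-(n-2)\deg\mu$, and we can increase $b(0)$ by $1$ because $\mu_0\ne0$. Since $d(\mu)\le(n-2)\sum_j|\mu_j|$, the resulting lower bound is positive. Now apply (D).
\end{proof}

\begin{lem}\label{std}
In $\calS$ we have
$$\Sat(\det)\star\delta\simeq\delta\star\Sat(\det),\qquad \Sat(\std)\star\delta\simeq\delta\star\Sat(\std\oplus\CC).$$
\end{lem}

\begin{proof}
Let $M=\Hom(\CC^{n-1},\CC^n)$. Both sides of the first formula equal $\omega_{zM(\calO)}[n(n-1)]$.

The object $\Sat(\std)$ is the dualizing sheaf of a projective space. So $\Sat(\std)\star\delta$ and $\delta\star\Sat(\std)$ are the $!$-pullbacks to $M(\calO)$ of $\pi_*\omega_Z$ and $\pi'_*\omega_{Z'}[2]$. Here $\pi,\pi'$ are the projections to $M$ from
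$$Z=\{(\varphi,\text{ a hyperplane containing }\on{im}\varphi)\},\qquad Z'=\{(\varphi,\text{ a line in }\ker\varphi)\}.$$
These varieties are smooth, of dimensions $\dim M$ and $\dim M-2$. The locus $M_s\subset M$ where $\dim\ker\varphi=s$ has codimension $s(s+1)$, and the fibers of $\pi$ and $\pi'$ over it are $\PP^s$ and $\PP^{s-1}$. Thus $\pi$ is semismall with relevant strata $M_0$ and $M_1$, while $\pi'$ is a small resolution of $\overline M_1$. By the decomposition theorem,
$$\pi_*\omega_Z\simeq\omega_M\oplus\IC(\overline M_1)[\dim M],\qquad \pi'_*\omega_{Z'}[2]\simeq\IC(\overline M_1)[\dim M].\qedhere$$
\end{proof}

\begin{prop}\label{bimod}
The functor $\Rep(H)\to\calS$, $W\mapsto\delta\star\Sat W$, extends to a functor of $(\Rep(G),\Rep(H))$-bimodules, where $\Rep(G)$ acts on $\Rep(H)$ by restriction.
\end{prop}

\begin{proof}
In this proof all representations are finite-dimensional. Let $\calA\subset\calS$ be the full subcategory of objects $\delta\star\Sat W$. By Lemma~\ref{discrete} its mapping spaces are discrete, and it is equivalent to the ordinary category of representations of $H$. In particular, it is closed under direct summands.

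The representations $\std$ and $\det^{\pm1}$ generate all representations of $G$ under tensor products, sums and summands. So Lemma~\ref{std} shows that $\calA$ is stable under the left action. This action commutes with the right action. It is therefore given by a monoidal functor $r$ from representations of $G$ to representations of $H$, and $r(\std)\simeq\std\oplus\CC$.

It suffices to show that $r$ is isomorphic to restriction as a monoidal functor. Indeed, an equivalence of ordinary bimodule categories with $\calA$ needs no higher coherences, and by semisimplicity it extends to the dg category $\Rep(H)$.

Recall the fiber functor of the Satake category \cite[\S5.2]{Zhu}. The equivariant cohomology of $\Sat V$ is a free $H^*(BG)$-module, and its two natural module structures coincide. Cup product makes it monoidal in $V$. Reducing modulo $H^{>0}(BG)$ and forgetting the grading, we obtain the forgetful functor $V\mapsto V$ with its monoidal structure. Our shifts can alter this structure only by signs which form a $2$-cocycle on $\ZZ$, and such a cocycle is a coboundary. With our normalization all these cohomology groups are even.

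Put $J=G(\calO)\times H(\calO)$, and let $\CC_J$ be the unit of $\Dmod(\pt/J)$. The point $0\in M(\calK)$ is fixed by both loop groups. So $!$-restriction to it is a functor of bimodules
$$\epsilon\colon\calS\to\Dmod(\pt/J),\qquad\epsilon(\delta)=\CC_J.$$
The right action on the target includes the even shifts of \S\ref{defs}. For $X\in\calA$ the complex $\epsilon(X)$ has even cohomology, so it is a finite sum of even shifts of $\CC_J$. Put
$$f(X)=\CC\otimes_{H^*(BJ)}\Ext^*(\CC_J,\epsilon X),$$
and forget the grading.

Let $s\colon\CC_J\to\Sat V\star\CC_J$ and $t\colon\CC_J\to\epsilon X$ be morphisms of any degree. They give the morphism $(\Sat V\star t)\circ s$ from $\CC_J$ to $\epsilon(\Sat V\star X)$. Since the two module structures mentioned above coincide, this defines a natural map
$$V\otimes f(X)\to f(\Sat V\star X).$$
It is an isomorphism, as one sees by splitting $\epsilon(X)$. In the same way we obtain
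$$f(X)\otimes W\simeq f(X\star\Sat W).$$
These isomorphisms are associative, because cup product is given by the same composition formula. They commute with each other by the interchange law, and no signs occur because all degrees are even.

Apply $f$ to the isomorphisms $\Sat V\star\delta\simeq\delta\star\Sat r(V)$. We see that $r$ commutes with the forgetful functors as a monoidal functor. By Tannakian reconstruction, $r$ is induced by a map of bialgebras $\CC[G]\to\CC[H]$, that is, by a homomorphism $H\to G$. As $r(\std)\simeq\std\oplus\CC$, this homomorphism is conjugate to the standard embedding.
\end{proof}

\subsection{The functor}\label{functor}
We define $\Psi$ by induction on $n$, taking the identity for $n=m$. Proposition~\ref{bimod} and convolution give a functor
$$\calH_{n-1,n}\to\Dmod(\Gr_n)\otimes_{\Rep(G)}\calS\to\Theta_n^{H(\calO)}.$$
It commutes with $G(\calK)$ and $\Rep(H)$ and takes $x$ to $\delta$. Tensoring it with $\Rep(G_m)$ over $\Rep(H)$, we get
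$$\alpha\colon\calH_{m,n}\to\calM:=\Theta_n^{H(\calO)}\otimes_{\Rep(H)}\Rep(G_m)=\Theta_n\otimes_{H(\calK)}\calH_{m,n-1}.$$
The functor already constructed for $(m,n-1)$ induces
$$\beta\colon\calM\to\Theta_n\otimes_{H(\calK)}\calC_{m,n-1}=\calC_{m,n}.$$
Set $\Psi=\beta\circ\alpha$. If $x'$ and $v'$ denote the distinguished objects for $(m,n-1)$, then $\alpha(x)=\delta\odot x'$ and $\Psi(x)=\delta\odot v'=v$. This proves Theorem~\ref{main}(1).

\section{Proof of Theorem \ref{main}(2)}

\subsection{Sketch of the proof}\label{sketch}
The functor $\Dmod(\Gr_n)\to\calH_{m,n}$, $F\mapsto F\star x$, has a continuous right adjoint. The resulting monad is convolution with $\Sat(\CC[G/G_m])$. Every representation of $G_m$ is a summand of a restriction from $G$. Hence $\calH_{m,n}^c$ is the thick subcategory generated by the objects $F\star x$ with $F$ compact. Since $\Psi(F\star x)=F\star v$, we have to prove two statements:

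\smallskip
(i) the objects $F\star v$ with $F$ compact generate $\calC_{m,n}^\coh$ as a thick subcategory;

(ii) the functor $\Psi$ is fully faithful on the objects $F\star x$ with $F$ compact.

\smallskip\noindent
Both rest on the observation that a matrix modulo $z^N$ and modulo column operations is the same thing as a lattice. This gives (i) by induction on supports. For Whittaker objects $F$ it reduces (ii) to the Pieri rule, and a boundedness argument then extends (ii) to all compact $F$.

\subsection{Orbits and lattices}\label{orbits}
Keep the notation of \S\ref{conv}. For $\varphi\in Q$ let $L_\varphi\in Y$ be the lattice with $L_\varphi/z^NL_0=\on{im}\varphi$. By the theory of elementary divisors, the orbits of $G(\calO)\times H(\calO)$ on $Q$ are
$$Q^\nu=\{\varphi\mid L_\varphi\in\Gr^\nu\},\qquad N=\nu_1\ge\nu_2\ge\dots\ge\nu_n\ge-N.$$
The map $p\colon Q^\nu\to\Gr^\nu$, $\varphi\mapsto L_\varphi$, is equivariant and hence smooth. Its fiber over $L$ consists of the surjections $\calO^{n-1}\to L/z^NL_0$. Since $\calO$ is local, $H(\calO)$ acts transitively on this fiber.

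The stabilizer of $\varphi$ in $H(\calO)$ is open in $1+\Hom(\calO^{n-1},\ker\varphi)$, so it is connected. If $\nu_2<N$, then $\ker\varphi\subset z\calO^{n-1}$, and the stabilizer is pro-unipotent. Thus $Q^\nu/H(\calO)\to\Gr^\nu$ is a gerbe with connected automorphism groups, which are pro-unipotent when $\nu_2<N$.

The variety of sublattices of colength $l$ in $L_0$ is rationally smooth, and its dualizing sheaf is $\Sat(\Sym^l)$ \cite{Lu}. Suppose that $F$ is supported on the part of $Y$ of degree $j$, and put $l=\deg\nu-j$. We have $b^{-1}(\varphi)=\{L\in Y\mid L\supset L_\varphi\}$. So \eqref{ba} and base change give
\begin{equation}\label{pieri}
(F\star\delta)|^!_{Q^\nu}\simeq p^!\big((F\star\Sat(\Sym^l))|^!_{\Gr^\nu}\big),
\end{equation}
where $\Sym^l=0$ for $l<0$. If $F$ is holonomic, the same formula holds for $*$-restrictions up to a shift, because $a$ is smooth and $b$ is proper.

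\begin{prop}\label{gen}
Let $J'$ be a product of groups $G_k(\calO)$. Suppose that it acts on a variety $P$, and on $Y$ and $Q$ through a homomorphism $J'\to G(\calO)$. The category of bounded coherent $J'\times H(\calO)$-equivariant complexes of $D$-modules on $P\times Q$ is generated, as a thick subcategory, by the complexes $b_*a^!F$ with $F$ bounded, coherent and $J'$-equivariant on $P\times Y$.
\end{prop}

\begin{proof}
Let $\calT$ be the thick subcategory generated by these complexes. Let $Q'\subset Q$ be a closed union of orbits. We show, by induction on the number of orbits, that $\calT$ contains every coherent equivariant $D$-module $X$ supported on $P\times Q'$. Choose an orbit $Q^\nu$ which is open in $Q'$, and put $Q''=Q'\setminus Q^\nu$.

The automorphism groups of the gerbe in \S\ref{orbits} are connected. Hence $X|_{P\times Q^\nu}\simeq p^!F_0$, where $F_0$ is a shift of a coherent $J'$-equivariant $D$-module on $P\times\Gr^\nu$. Extend $F_0$ to a coherent equivariant object $F$ on $P\times\overline{\Gr^\nu}$, and put $X'=b_*a^!F\in\calT$.

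The variety $a^{-1}(\overline{\Gr^\nu})$ is irreducible. The pairs $(L_\varphi,\varphi)$ with $\varphi\in Q^\nu$ form a dense open subset in it, and this subset is the full preimage of $Q^\nu$. Therefore $X'$ is supported on $P\times\overline{Q^\nu}$, and it agrees with $X$ on $P\times Q^\nu$.

The modules $H^i(X')$ with $i\ne0$ are supported on $P\times Q''$, so they lie in $\calT$ by induction. Hence $H^0(X')\in\calT$. Both $X$ and $H^0(X')$ map to the zeroth direct image of their common restriction to $P\times Q^\nu$. The sum $X''$ of the two images is coherent. The maps $X\to X''\leftarrow H^0(X')$ have kernels and cokernels supported on $P\times Q''$. So $X\in\calT$.
\end{proof}

\subsection{Proof of (i)}
We may assume that $m<n$. For compact $F$ the object $F\star v$ belongs to $\calC_{m,n}^\coh$ by \eqref{ba}.

For the converse, let $v_k$ be the vacuum of $\calC_{m,k}$. For $m\le k\le n$, the functor $F\mapsto F\star v_k$ induces a functor
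$$q_k\colon(\calE_k\otimes\Dmod(\Gr_k))^{\bH_k(\calO)}\to\calC_{m,n}.$$
Let $\calT_k$ be the thick subcategory generated by the images of coherent objects under $q_k$. Then $\calC_{m,n}^\coh\subset\calT_m$, and $\calT_n$ is generated by the objects $F\star v$ with $F$ compact. It remains to check that $\calT_k\subset\calT_{k+1}$ for $k<n$.

The functor $q_k$ factors through the convolution functor
$$(\calE_k\otimes\Dmod(\Gr_k))^{\bH_k(\calO)}\to\big(\calE_k\otimes_{G_k(\calK)}\Dmod(\Gr_k)\big)^{\bH_{k+1}(\calO)}=\calE_k^{\bH_k(\calO)}.$$
Up to shifts, this is the direct image along a fibration with fiber $\Gr_k$. The fiber is ind-proper, so coherence is preserved. Next,
$$\calE_k^{\bH_k(\calO)}=\big(\calE_{k+1}\otimes\Theta_{k+1}^{G_k(\calO)}\big)^{\bH_{k+1}(\calO)}.$$
The transition functors of \S\ref{defs} are fully faithful. Hence a coherent object of this category comes from a bounded coherent equivariant complex on some $P\times Q$. Here $P$ is a finite-dimensional subquotient of the space underlying $\calE_{k+1}$, and $Q$ is as in \S\ref{conv} with $k+1$ in place of $n$. Apply Proposition~\ref{gen} with $J'=\bH_{k+1}(\calO)$. Since $(F\star\delta)\odot v_k=F\star v_{k+1}$, the image of our object lies in $\calT_{k+1}$. This proves (i).

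\subsection{Whittaker objects}\label{whit}
Let $I^+\subset G(\calO)$ be the preimage of the upper unitriangular group, equipped with the standard generic character. Put $\varrho=(n-1,\dots,1,0)$. For dominant $\lam$, the orbit $X_\lam=I^+z^{\lam+\varrho}L_0$ is an open affine cell in $\Gr^{\lam+\varrho}$. It carries a rank one Whittaker local system.

We use the Iwahori--Whittaker form of the geometric Casselman--Shalika formula \cite[\S2.2]{ABBGM}, \cite{BGMRR}. It says that the $!$- and $*$-extensions of each of these local systems coincide. Moreover, if $\Delta$ is the extension for $\lam=0$, then $\Delta\star\Sat(V^\lam)$ is a shift of the extension from $X_\lam$. In particular,
\begin{equation}\label{cs}
\Hom(\Delta\star\Sat V,\Delta\star\Sat V')=\Hom_G(V,V'),
\end{equation}
and this complex is concentrated in degree $0$.

\begin{prop}\label{w}
Put $w=\Delta\star\delta\in\Theta_n^{H(\calO)}$.
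\begin{enumerate}
\item The object $w$ is compact in $\Theta_n^{H(\calO)}$.
\item For every representation $W$ of $H$, the natural map
$$W^H\to\Hom_{\Theta_n^{H(\calO)}}(w,w\star\Sat W)$$
is an isomorphism.
\item The complex $\Hom_{\Theta_n}(wh,w)$ has finite-dimensional cohomology for all $h\in H(\calK)$. It vanishes outside finitely many double cosets of $H(\calO)$.
\end{enumerate}
\end{prop}

\begin{proof}
The case $n=1$ is trivial, so let $n\ge2$. Take $N\ge n$ and put $\kappa=(N-n+1,0,\dots,0)$. By \eqref{pieri}, the restriction of $w$ to $Q^\nu$ comes from $\Delta\star\Sat(\Sym^l)$. This is the clean extension from
$$X_{(l,0,\dots,0)}\subset\Gr^{(n-1+l,n-2,\dots,0)}.$$
Since $\nu_1=N$, only $\nu=\kappa+\varrho$ contributes. The same holds for $*$-restrictions. Hence $w$ is both the $!$- and the $*$-extension of a shifted rank one local system on $\Omega=p^{-1}(X_\kappa)$. The stabilizers of points of $\Omega$ in $H(\calO)$ are pro-unipotent, and (1) follows.

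Let $\lam$ be dominant, and take $N$ large compared with $\lam$. Put $l=\deg\kappa-\deg\lam$. Pullback along the gerbe $\Omega/H(\calO)\to X_\kappa$ is fully faithful. So \eqref{pieri} and \eqref{cs} give, up to a shift,
\begin{align*}
\Hom(w,\Delta\star\Sat V^\lam\star\delta)&\simeq\Hom\big(\Delta\star\Sat V^\kappa,\Delta\star\Sat(V^\lam\otimes\Sym^l)\big)\\
&=\Hom_G(V^\kappa,V^\lam\otimes\Sym^l).
\end{align*}
By the Pieri rule, the last space is one-dimensional if $\lam_1\ge0\ge\lam_n$ and $\lam_2=\dots=\lam_{n-1}=0$, and it is zero otherwise. By the branching rule, this is also the dimension of $(V^\lam)^H$.

Now $\Delta\star\Sat V^\lam\star\delta=w\star\Sat(V^\lam|_H)$ by Proposition~\ref{bimod}. The map in (2) is injective because $w\ne0$. By the dimension count, it is an isomorphism for $W=V^\lam|_H$. Every irreducible $W$ is a summand of such a representation, and direct sums are handled by (1). This proves (2).

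The objects $w$ and $wh$ are holonomic, which gives the first claim of (3). Let $\widetilde\Omega$ be the preimage of $\Omega$ in $\Hom(\calK^{n-1},\calK^n)$. By cleanness, $\Hom(wh,w)=0$ unless $\widetilde\Omega h$ meets $\widetilde\Omega$. A matrix in $\widetilde\Omega$ is integral and has elementary divisors $1,z,\dots,z^{n-2}$. So it has a left inverse with entries in $z^{-n}\calO$. If $\varphi$ and $\varphi h$ both lie in $\widetilde\Omega$, then $h$ and $h^{-1}$ have entries in $z^{-n}\calO$. Such $h$ form finitely many double cosets.
\end{proof}

\subsection{Proof of (ii)}
For $S\in\Sph_n$ consider the map induced by $\Psi$,
$$c(S)\colon\Hom_{\calH_{m,n}^{G(\calO)}}(x,S\star x)\to\Hom_{\calC_{m,n}^{G(\calO)}}(v,S\star v).$$
By (C), the map $\Hom(F\star x,F'\star x)\to\Hom(F\star v,F'\star v)$ is $c(F^\vee\star F')$. So (ii) follows from the next proposition, which completes the proof of Theorem~\ref{main}(2).

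\begin{prop}\label{ff}
The map $c(S)$ is an isomorphism for every small $S$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=m$ being trivial. Shift the $t$-structure of $\Sph_n$ on each component so that the objects $\Sat V$ lie in its heart. Below, $V$ is a finite-dimensional representation of $G$.

\smallskip\noindent
\emph{Step 1. The source and the target of $c(\Sat V)$ lie in degrees $\ge0$, and $c(\Sat V\otimes E)=c(\Sat V)\otimes E$ for every vector space $E$.}

The source of $c(S)$ is the equivariant cohomology of the $!$-stalk of $S\star\Sat(\CC[G/G_m])$ at the base point. For $S=\Sat V$ this stalk lies in degrees $\ge0$. So the claims about the source follow from (D).

Now consider the target. The functor $q$ is obtained by a relative tensor product from de Rham cohomology on the affine Grassmannian of $\bH_{m+1}$. This Grassmannian is ind-proper. By (B), $q$ has a continuous right adjoint, and the monad is convolution with the dualizing sheaf $\omega$ of the Grassmannian. Write $\delta$ also for $\delta\boxtimes\dots\boxtimes\delta$. By (D), the target of $c(S)$ is the $\bH_m(\calO)\times G(\calO)$-equivariant cohomology of
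\begin{equation}\label{monopole}
\Hom_{\calE_m}(\delta,(\omega\boxtimes S)\star\delta).
\end{equation}
This complex depends continuously on $S$. By (D) again, it is enough to show that it lies in degrees $\ge0$ for $S=\Sat V$.

Apply Lemma~\ref{estimate} to the group $G_{m+1}\times\dots\times G_n$ and a coweight $\mu=(\mu^{m+1},\dots,\mu^n)$. Put $\mu^m=0$. The sum of the degrees \eqref{degree} telescopes, and we get
$$a(\mu)=(n-1)\deg\mu^n+\sum_{k=m+1}^ne(\mu^k,\mu^{k-1}).$$
We can take $b(\mu)=d(\mu^n)-(n-1)\deg\mu^n$. Therefore
$$a(\mu)+b(\mu)-2\dim\Gr^\mu=\sum_{k=m+1}^n\big(e(\mu^k,\mu^{k-1})-d(\mu^k)-d(\mu^{k-1})\big).$$
Each summand is nonnegative. Indeed, for real $t$ let $i(t)$ and $j(t)$ be the numbers of entries of $\mu^k$ and $\mu^{k-1}$ which exceed $t$. The $k$-th summand is the integral over $t$ of
$$i(k-1-j)+j(k-i)-i(k-i)-j(k-1-j)=(i-j)(i-j-1)\ge0.$$

\smallskip\noindent
\emph{Step 2. Put $\Pi=\Delta^\vee\star\Delta$. Then $c(\Pi\star\Sat V)$ is an isomorphism.}

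Let $U=V|_{G_m}$, so that $\Sat V\star x=x\otimes U$. By (C), we have to show that $\Psi$ induces an isomorphism on $\Hom(\Delta\star x,\Delta\star x\otimes U)$. We check this for the functors $\alpha$ and $\beta$ of \S\ref{functor} separately.

We have $\alpha(\Delta\star x)=w\odot x'$. By adjunction, \eqref{cs} and Proposition~\ref{w}(2),
\begin{align*}
\Hom_{\calH_{m,n}}(\Delta\star x,\Delta\star x\otimes U)&=\Hom(\Delta,\Delta\star\Sat(\Ind_{G_m}^GU))=U^{G_m},\\
\Hom_\calM(w\odot x',w\odot x'\otimes U)&=\Hom(w,w\star\Sat(\Ind_{G_m}^HU))=U^{G_m}.
\end{align*}
Both identifications are inverse to the maps out of $U^{G_m}$ given by the action of $\Rep(G_m)$. Since $\alpha$ commutes with this action, it induces an isomorphism.

To treat $\beta$, consider the $H(\calK)$-equivariant functor
$$\Dmod(H(\calO)\backslash H(\calK))\to\Theta_n,\qquad T\mapsto w\star T.$$
By Proposition~\ref{w}(1) and (C) it preserves compactness. So it has a continuous right adjoint, which is equivariant by (B). The monad is then convolution with an object $S_w\in\Sph_{n-1}$, whose $!$-stalk at $h$ is $\Hom_{\Theta_n}(wh,w)$. By Proposition~\ref{w}(3), the object $S_w$ is small.

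Tensor this adjunction over $H(\calK)$ with an arbitrary $H(\calK)$-category $\calC'$. For $y,y'\in\calC'^{\,H(\calO)}$ we obtain
$$\Hom_{\Theta_n\otimes_{H(\calK)}\calC'}(w\odot y,w\odot y')=\Hom_{\calC'^{H(\calO)}}(y,S_w\star y'),$$
naturally in $\calC'$. Apply this to $\calH_{m,n-1}\to\calC_{m,n-1}$, and note that $x'\otimes U=\Sat(V|_H)\star x'$. The map induced by $\beta$ becomes the map $c(S_w\star\Sat(V|_H))$ for the pair $(m,n-1)$. It is an isomorphism by induction.

\smallskip\noindent
\emph{Step 3. Conclusion.}

The object $\Pi$ is coherent by (C). By (C) and \eqref{cs}, the complex $\Hom_{\Sph_n}(\Sat V,\Pi)$ is $\Hom_G(V,\CC)$, placed in degree $0$. So the lowest nonzero cohomology object of $\Pi$ is $\one$, in degree $0$. Hence there is an exact triangle
$$\one\to\Pi\to\Pi',$$
where $\Pi'$ is coherent and lies in degrees $\ge1$.

Let $C(S)$ be the cone of $c(S)$. By Step 1, all $C(\Sat V)$ lie in degrees $\ge-1$. Suppose that they do not all vanish, and let $i$ be the least degree in which one of them has cohomology. The object $\Pi'\star\Sat V$ is a finite extension of objects $\Sat V'[-j]$ with $j\ge1$. Hence $C(\Pi'\star\Sat V)$ lies in degrees $\ge i+1$. By Step 2,
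$$C(\Sat V)\simeq C(\Pi'\star\Sat V)[-1],$$
so $C(\Sat V)$ lies in degrees $\ge i+2$ for every $V$. This contradicts the choice of $i$. Thus $C(\Sat V)=0$ for all $V$.

Finally, a small object is a finite extension of shifts of objects $\Sat V\otimes E$. By Step 1, $C$ vanishes on all of these.
\end{proof}

\section{Proof of Theorem \ref{main}(3)}

\subsection{Compact generators}\label{compactgen}
Let $m=0$ and $n\ge1$. Put $J=G_1(\calO)\times\dots\times G_n(\calO)$ and
$$\Lambda=H^*(BJ)=\Lambda_1\otimes\dots\otimes\Lambda_n,\qquad\Lambda_k=H^*(BG_k).$$
The action of $\Dmod(\pt/J)$ on $\calE_0^J$ gives a functor
$$\Dmod(\pt/J)\to\calC_{0,n}^{G(\calO)},\qquad T\mapsto q(\delta\otimes T),$$
which takes the unit to $v$. Let $T_0$ be the Koszul complex of the unit with respect to the Chern classes generating $\Lambda$, and put $u=q(\delta\otimes T_0)$.

Up to a shift, $T_0$ is the direct image of $\CC$ under $\pt\to\pt/J$. It is a compact generator of $\Dmod(\pt/J)$ \cite{DG}. By (D), the functor $\Hom(\delta\otimes T_0,-)$ on $\calE_0^J$ is a shift of the non-equivariant functor $\Hom(\delta,-)$, so $\delta\otimes T_0$ is compact. As $q$ has a continuous right adjoint, $u$ is compact in $\calC_{0,n}^{G(\calO)}$. By (C), the objects $F\star u$ with $F$ compact are compact in $\calC_{0,n}$.

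These objects generate $\calC_{0,n}$ under colimits. Indeed, $\calE_0^{\bH_0(\calO)}$ is generated by compact objects, and these are coherent \cite{DG}. So $\calC_{0,n}$ is generated by $\calC_{0,n}^\coh$, and hence by the objects $F\star v$, by statement (i) of \S\ref{sketch}. Finally, $v$ lies in the subcategory generated by $u$, because $T_0$ is a generator.

\subsection{The Chern classes}\label{chern}
By the derived Satake equivalence and (D), the endomorphism algebra of $x$ in $\calH_{0,n}^{G(\calO)}$ is $\sA_n$. By Proposition~\ref{ff} with $S=\one$, the same is true for $v$ in $\calC_{0,n}^{G(\calO)}$. So the thick subcategories generated by $x$ and by $v$ are both equivalent to the category of perfect $\sA_n$-modules. In particular, $u=\Psi(x\otimes K)$ for a perfect module $K$, whose cohomology is $\Ext^*(v,u)$. We also obtain a homomorphism
$$\iota_n\colon\Lambda\to\Ext^*(v,v)=\CC[\gl_n].$$

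For $S=\one$ the complex \eqref{monopole} has only even cohomology, by Lemma~\ref{estimate} and \eqref{degree}. Hence its equivariant cohomology $\Ext^*(v,v)$ is free over $\Lambda$. The Chern classes therefore form a regular sequence in $\CC[\gl_n]$. Forming the cones which define $u$ one at a time, we get
\begin{equation}\label{K}
H^*(K)=\CC[\gl_n]/(\iota_n(\Lambda^{>0})).
\end{equation}

\begin{lem}\label{GT}
The zero locus of $\iota_n(\Lambda^{>0})$ in $\gl_n$ is $\calZ_n$.
\end{lem}

\begin{proof}
Let $B$ be the algebra $\Ext^*(\delta\odot x',\delta\odot x')$, computed in $\calM^{G(\calO)}=\calS\otimes_{\Rep(H)}\Vect$. By (D) and the estimate in Lemma~\ref{discrete},
$$B=\bigoplus_W\Ext^*_\calS(\delta,\delta\star\Sat W)\otimes W^*,$$
where $W$ runs over the irreducible representations of $H$. The group $H$ acts on $B$, and
$$B^H=\Ext^*_\calS(\delta,\delta)=\Lambda_{n-1}\otimes\Lambda_n.$$

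The functor $\alpha$ is obtained by base change from a $\Rep(H)$-linear functor, so it induces an $H$-equivariant map $\CC[\gl_n]\to B$. On each isotypic component this map comes from a direct summand of some $c(\Sat V)$ for the pair $(n-1,n)$. By Proposition~\ref{ff} it is an isomorphism. Hence $\iota_n$ identifies $\Lambda_{n-1}\otimes\Lambda_n$ with $\CC[\gl_n]^H$.

For $\xi\in\gl_n$ let $\xi'\in\gl_{n-1}$ be its upper left corner. It is classical that $\CC[\gl_n]^H$ is generated by the coefficients of the characteristic polynomials of $\xi$ and $\xi'$. So the elements of positive degree in $\Lambda_{n-1}\otimes\Lambda_n$ cut out the locus where $\xi$ and $\xi'$ are nilpotent. This proves the lemma for $n\le2$.

Let $n\ge3$. The functor
$$\delta\odot-\colon\calH_{0,n-1}^{H(\calO)}\to\calM^{G(\calO)}$$
is also obtained by base change from a $\Rep(H)$-linear functor. It gives an $H$-equivariant graded homomorphism
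$$\theta\colon\CC[\gl_{n-1}]\to B=\CC[\gl_n].$$
Under $\beta$ it corresponds to the functor $\delta\odot-$ on $\calC_{0,n-1}^{H(\calO)}$, which preserves the Chern classes. Hence $\theta\circ\iota_{n-1}=\iota_n$ on $\Lambda_1\otimes\dots\otimes\Lambda_{n-1}$.

The homomorphism $\theta$ is the pullback along an $H$-equivariant linear map $\gl_n\to\gl_{n-1}$. Such a map has the form
$$\xi\mapsto t_1\xi'+(t_2\on{tr}\xi'+t_3\on{tr}\xi)\cdot\mathrm{Id}.$$
Since $\theta\circ\iota_{n-1}$ is injective on $\Lambda_{n-1}$, which has Krull dimension at least $2$, we have $t_1\ne0$. On the locus where $\xi$ and $\xi'$ are nilpotent, the map is therefore a nonzero multiple of $\xi\mapsto\xi'$. By induction on $n$, the zero locus of $\iota_n(\Lambda^{>0})$ consists of the nilpotent $\xi$ with $\xi'\in\calZ_{n-1}$. This is $\calZ_n$.
\end{proof}

\subsection{End of the proof}
By \eqref{K} and Lemma~\ref{GT}, the support of $K$ is $\calZ_n$. A perfect $\sA_n$-module generates, as a thick subcategory, all perfect modules whose support is contained in its own \cite{CI}. Hence $(\calH_{0,n})_{\calZ_n}$ is compactly generated by the objects
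$$(F\star x)\otimes K=F\star(x\otimes K),\qquad F\in\Dmod(\Gr_n)^c.$$
By Theorem~\ref{main}(2), the functor $\Psi$ is fully faithful on these objects. It takes them to the objects $F\star u$, which are compact generators of $\calC_{0,n}$ by \S\ref{compactgen}. So $\Psi$ restricts to an equivalence $(\calH_{0,n})_{\calZ_n}\simeq\calC_{0,n}$. This completes the proof of Theorem~\ref{main}. \qed

\end{document}
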